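\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,geometry}
\usepackage{enumitem}\setlist[enumerate]{label={\upshape(\arabic*)}}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rmk}[defn]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
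\newcommand{\so}{\mathfrak{so}}
\newcommand{\Mt}{\widetilde{M}}

\title[The Chow ring of Lagrangian fibered varieties of OG10-type]{THE CHOW RING OF LAGRANGIAN FIBERED HYPERK\"AHLER VARIETIES OF OG10-TYPE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Beauville--Voisin conjecture and construct a multiplicative Chow--K\"unneth decomposition for every hyperk\"ahler variety of OG10-type with a non-zero isotropic divisor class. This covers all such varieties with a Lagrangian fibration, among them the intermediate Jacobian fibrations of all smooth cubic fourfolds, and all those of Picard rank at least five. The decomposition is the eigenspace decomposition of the grading operator in a lift of the N\'eron--Severi Lie algebra to the ring of correspondences.
\end{abstract}

\maketitle

\section{Introduction and results}

Beauville \cite{Bea} conjectured that the Bloch--Beilinson filtration on the Chow ring of a hyperk\"ahler variety splits. Two forms of this conjecture make sense without the filtration. The \emph{Beauville--Voisin conjecture} \cite{V08} says that the subring generated by divisors and Chern classes injects into cohomology. The conjecture of Shen and Vial \cite{SV} asks for a \emph{multiplicative Chow--K\"unneth decomposition}. For Hilbert schemes of points of $K3$~surfaces, such a decomposition comes from a lift of the N\'eron--Severi Lie algebra to correspondences \cite{O,NOY}. Kretschmer \cite{K} studies the same picture for $K3^{[2]}$-type. He observes that, in the absence of Nakajima operators, one lacks an injectivity theorem for the cycle class map which allows arbitrary divisor classes. We prove such a theorem, together with the lift and its multiplicativity, for the Lagrangian fibered members of O'Grady's ten-dimensional deformation class.

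\subsection{Conventions.}
Hyperk\"ahler varieties are projective. Chow groups, N\'eron--Severi groups and cohomology have rational coefficients unless stated otherwise. We write $\fh(X)$ for the contravariant Chow motive of $X$ and $\LL$ for the Lefschetz motive, and we set $\CH^p(M)=\Hom(\LL^p,M)$ for a motive $M$. The small diagonal defines the product $\mu\colon\fh(X)\otimes\fh(X)\to\fh(X)$. Our results concern the varieties $X$ satisfying the following condition.
\begin{equation}\label{I}\tag{I}
\parbox{0.82\textwidth}{$X$ is a complex hyperk\"ahler variety of OG10-type, and $\NS(X)$ contains a non-zero class which is isotropic for the Beauville--Bogomolov form.}
\end{equation}
Such a class exists whenever $X$ is birational to a Lagrangian fibered hyperk\"ahler variety. Examples are the tenfolds of Laza, Sacc\`a and Voisin \cite{LSV,Sa}, their twisted versions \cite{V18}, and the resolved moduli spaces of Li, Pertusi and Zhao \cite{LPZ2}. By Meyer's theorem, it also exists whenever the Picard rank $\rho(X)$ is at least $5$.

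\subsection{Lefschetz actions and the splitting of the Chow ring.}
Let $\fg_{\NS}(X)$ be the N\'eron--Severi Lie algebra of $X$. It is generated by the Lefschetz triples $(e_a,f_a,h)$ of divisor classes, see Subsection~\ref{LLV}.

\begin{thm}\label{split}
Let $X$ satisfy \eqref{I}. There is a Lie algebra homomorphism
\[
\varphi\colon\fg_{\NS}(X)\longrightarrow\CH^\ast(X\times X),\qquad \varphi(e_a)=\Delta_\ast(a),
\]
which lifts the action on cohomology and has the following properties.
\begin{enumerate}
\item The lift $H:=\varphi(h)$ equals $\sum_{k=0}^{10}(2k-10)\pi_{2k}$ for a Chow--K\"unneth decomposition $\Delta=\sum_k\pi_{2k}$.
\item This decomposition is multiplicative, that is, $\pi_{2k}\circ\mu\circ(\pi_{2i}\otimes\pi_{2j})=0$ for $k\neq i+j$. In particular, if $\CH^i(X)_s$ denotes the eigenspace of $H_\ast$ in $\CH^i(X)$ for the eigenvalue $2i-10-s$, then
\[
\CH^i(X)_s\cdot\CH^j(X)_t\subseteq\CH^{i+j}(X)_{s+t}.
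\]
\item Divisors and Chern classes lie in $\CH^\ast(X)_0$. The subalgebra $\so(\NS(X))$ acts on $\CH^\ast(X)$ by derivations which annihilate the Chern classes.
\end{enumerate}
\end{thm}

This is the analog, for the varieties \eqref{I}, of the two conjectures in the introduction of \cite{K}. Multiplicative decompositions were constructed earlier for Hilbert schemes of $K3$~surfaces \cite{Vial,NOY}, for generalized Kummer varieties \cite{FTV} and for Fano varieties of lines \cite{SV,FLV1}, among other examples.

\subsection{The Beauville--Voisin conjecture.}
Let $\mathfrak{B}\in H^2(X)\otimes H^2(X)$ be the Beauville--Bogomolov class. Given a lift $L\in\CH^2(X\times X)$ of $\mathfrak B$, let $R^\ast(X^k)\subseteq\CH^\ast(X^k)$ be the subring generated by all pullbacks of divisors, of Chern classes of $X$, of $L$ and of the diagonal.

\begin{thm}\label{BV}
Let $X$ satisfy \eqref{I}. Then the Beauville--Voisin conjecture holds for $X$. More generally, there is a symmetric lift $L$ of $\mathfrak B$ such that the cycle class map is injective on $R^\ast(X^k)$ whenever $\lfloor 5k/2\rfloor\leq 24-\rho(X)$.
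\end{thm}

The inequality always holds for $k=1$. Under \eqref{I}, injectivity on the subring generated by divisors alone follows from work of Rie\ss{} \cite{R16} and Mongardi--Onorati \cite{MO}. The Beauville--Voisin conjecture is known for Fano varieties of lines \cite{V08}, generalized Kummer varieties \cite{Fu} and Hilbert schemes of $K3$~surfaces \cite{MN}. We also obtain two statements of the kind predicted by O'Grady \cite{OG} and Voisin \cite{V22}.

\begin{cor}\label{zero}
Let $X$ satisfy \eqref{I}, and let $o\in\CH_0(X)$ be the multiple of $c_{10}(X)$ of degree one.
\begin{enumerate}
\item The modified diagonal $\Gamma^{11}(X,o)\in\CH_{10}(X^{11})$ vanishes.
\item Two points $x,y\in X$ have the same class in $\CH_0(X)$ if and only if $L_\ast(x)=L_\ast(y)$ in $\CH^2(X)$.
\end{enumerate}
\end{cor}

\subsection{The Chow motive.}
All of the above follows from a description of $\fh(X)$ as an algebra. Let $\ft$ be a motive with a perfect symmetric pairing. For a partition $\lambda$ we denote by $\ft_\lambda$ the traceless part of the corresponding Schur functor of $\ft$. A morphism is \emph{tautological} if it is built from the pairing, its inverse, and permutations of tensor factors. Precise definitions are in Subsection~\ref{taut}.

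\begin{thm}\label{motive}
Let $X$ satisfy \eqref{I}. There is a direct summand $\ft$ of $\fh(X)$, of rank $22$ and degree $2$ and with a perfect symmetric pairing, such that $\fh(X)$ is isomorphic to a direct sum of Tate twists of motives $\ft_\lambda$ with $\lambda\subseteq(5)$ or $\lambda\subseteq(2,2)$. The isomorphism can be chosen so that the product $\mu$ and the Chern classes of $X$ are tautological.
\end{thm}

Floccari, Fu and Zhang \cite{FFZ} showed that the motives of the tenfolds of \cite{LPZ2} lie in the tensor category generated by the cubic fourfold; see \cite{Ped} for related results on the tenfolds of \cite{LSV}. The Lefschetz standard conjecture was proved for the latter in \cite{ACLS}, and for all varieties of OG10-type by Hartlieb and Shah \cite{HS}. These results do not determine the intersection product modulo rational equivalence, which is the main content of Theorem~\ref{motive}.

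We first treat the tenfold $\Mt$ attached in \cite{LPZ2} to the generic cubic fourfold $Y$. As in the work of Fu, Laterveer and Vial \cite{FLV2}, the problem is transferred to cycles on powers of $Y$. They control such cycles on $Y^4$, whereas the product of $\Mt$ is a priori a cycle on $Y^{15}$. We close this gap from both sides. A study of plane sections extends the control to $Y^{10}$, apart from two alternating components. Associativity and a rational self-map of $\Mt$ then reduce the product to this range. Finally, we pass from $\Mt$ to all varieties \eqref{I} by Tate--Shafarevich twists and specialization.

\begin{rmk}
The argument does not reach varieties of OG10-type with anisotropic N\'eron--Severi space, such as those of Picard rank one. Nor do we prove that the cycle class map is injective on all of $\CH^\ast(X)_0$.
\end{rmk}

\section{Preliminaries}

\subsection{The N\'eron--Severi Lie algebra.}\label{LLV}
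Let $X$ be a hyperk\"ahler variety of dimension $2n$. Let $\widetilde H$ be the orthogonal sum of $H^2(X)$, placed in degree $0$, and a hyperbolic plane whose isotropic lines have degrees $\pm2$. By \cite{LL,Ver}, the Lie algebra $\fg(X)$ generated by all Lefschetz triples is $\so(\widetilde H)\cong\bigwedge^2\widetilde H$. Replacing $H^2(X)$ by $\NS(X)$ gives the subalgebra $\fg_{\NS}(X)$. The subalgebra $\so(H^2(X))$ acts on $H^\ast(X)$ by derivations and annihilates the Chern classes. It contains the Lie algebra of the special Mumford--Tate group of $H^\ast(X)$, see \cite{GKLR}.

The subring $V\subseteq H^\ast(X)$ generated by $H^2(X)$ is the irreducible $\fg(X)$-module of highest weight $(n)$. For $K3^{[2]}$-type it is all of $H^\ast(X)$.

\begin{thm}[\cite{GKLR}]\label{GKLR}
If $X$ is of OG10-type, then $H^\ast(X)$ is the direct sum of $V$ and the irreducible $\fg(X)$-module of highest weight $(2,2)$.
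\end{thm}

The piece $N$ of lowest degree of the second summand lies in $H^6(X)$. As an $\so(H^2(X))$-module it is the traceless part of $\Sym^2H^2(X)$. By irreducibility,
\begin{equation}\label{gen}
H^\ast(X)=V\oplus V\cdot N.
\end{equation}

\subsection{Tautological morphisms.}\label{taut}
We work over a subfield of $\C$. A \emph{quadratic motive of rank $r$} is a Chow motive $\ft$ together with a symmetric morphism $q\colon\ft\otimes\ft\to\LL^2$ inducing $\ft\cong\ft^\vee\otimes\LL^2$, such that the Betti realization $T$ of $\ft$ has dimension $r$ and is concentrated in degree $2$. Let $q^\vee\colon\LL^2\to\ft\otimes\ft$ be the inverse form.

A morphism between direct sums of motives $\ft^{\otimes a}\otimes\LL^i$ is \emph{tautological} if it is obtained from $q$, $q^\vee$ and permutations by Tate twists, tensor products, compositions and linear combinations. We have $q\circ q^\vee=r$. Hence the tautological morphisms $\ft^{\otimes a}\otimes\LL^i\to\ft^{\otimes b}\otimes\LL^j$ vanish unless $a+i=b+j$, and in that case they are spanned by the perfect matchings of the $a+b$ factors. The fundamental theorems of invariant theory \cite{Weyl} give the following.

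\begin{lem}\label{Weyl}
Let $a+i=b+j$. If $a+b\leq2r$, then realization is a bijection from the tautological morphisms $\ft^{\otimes a}\otimes\LL^i\to\ft^{\otimes b}\otimes\LL^j$ to the $\mathrm O(T)$-equivariant maps $T^{\otimes a}\to T^{\otimes b}$. If $a+b<r$, then every $\mathrm{SO}(T)$-equivariant map between these spaces is $\mathrm O(T)$-equivariant.
\end{lem}

Now let $r=22$. By a \emph{representation} we mean an evenly graded representation of $\mathrm O(T)$ which is a direct summand of a finite sum of shifted tensor powers $T^{\otimes a}$ with $a\leq22$. The smallest possible bound on $a$ is its \emph{length}. Taking images of tautological idempotents, Lemma~\ref{Weyl} yields a functor $\Phi$ from representations to Chow motives, with $\Phi(T)=\ft$, such that the realization of $\Phi(R)$ is $R$. It commutes with duals, and with tensor products as long as the lengths add up to at most $22$. This is a form of the universal property of Deligne's category \cite[\S9]{Del}. The morphisms in the image of $\Phi$ are again called tautological.

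For a partition $\lambda$ of $m\leq11$, let $T_\lambda\subseteq T^{\otimes m}$ be the irreducible representation of traceless tensors of type $\lambda$, and put $\ft_\lambda=\Phi(T_\lambda)$. Duality gives the following criterion.

\begin{lem}\label{crit}
Let $R$ and $R'$ be representations whose lengths add up to at most $11$. If $\CH^\ast(\ft_\lambda)=0$ for every non-trivial $T_\lambda$ occurring in $R\otimes R'$, then every morphism $\Phi(R)\to\Phi(R')$ is tautological.
\end{lem}

\begin{defn}\label{deftaut}
A hyperk\"ahler variety $X$ has a \emph{tautological motive} if there are a quadratic motive $\ft$ of rank $22$, a representation $A$ of length at most $5$ and an isomorphism $\fh(X)\cong\Phi(A)$ such that
\begin{enumerate}
\item the degree two part $A^2$ is the sum of $T$ and a trivial representation, and
\item the product $\mu$ and the Chern classes $c_i(X)\colon\LL^i\to\fh(X)$ are tautological.
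\end{enumerate}
\end{defn}

In this situation we identify $A$ with $H^\ast(X)$. The unit and the degree map $\int_X\colon\fh(X)\to\LL^{\dim X}$ are tautological because $\CH^0(X)=\Q$. Hence so are the Poincar\'e pairing and its inverse, the diagonal.

\subsection{The generic cubic fourfold.}\label{cubic}
Let $Y\subseteq\PP^5$ be a cubic fourfold whose $56$ coefficients are algebraically independent complex numbers. We regard $Y$ as a variety over the field $K\subseteq\C$ which they generate over $\overline\Q$. Let $\eta$ be the hyperplane class. The \emph{primitive projector} $\Delta_Y-\frac13\sum_{i=0}^4\eta^i\times\eta^{4-i}$ gives
\[
\fh(Y)=\bigoplus_{i=0}^4\LL^i\ \oplus\ (\ft\otimes\LL),
\]
and the intersection pairing makes $\ft$ a quadratic motive of rank $22$ over $K$. Since $Y_\C$ is very general, the special Mumford--Tate group of $T$ is $\mathrm{SO}(T)$, and $Y_\C$ contains no plane. Cycles over $K$ extend to the universal family. So the Franchetta property for fourth powers of cubic fourfolds has the following consequence.

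\begin{thm}[\cite{FLV2}]\label{FLV}
Over $K$, the cycle class map is injective on $\CH^\ast(Y^4)$. In particular, $\CH^\ast(\ft_\lambda)=0$ for $0<|\lambda|\leq4$.
\end{thm}

Let $F$ be the Fano variety of lines of $Y$, with Pl\"ucker class $g$. The universal line defines $z_F\colon\ft\to\fh(F)$, which identifies $T$ with the primitive part of $H^2(F)$ \cite{BD}. Since $\mathrm{End}(\ft)=\Q$, a multiple of ${}^tz_F\circ g^2$ is a left inverse of $z_F$. Thus $\ft$ is a direct summand of $\fh(F)$. For $Z$ smooth, projective and connected over $\C$ we have $\Pic(Z\times F_\C)_\Q=\Pic(Z)_\Q\oplus\Q g$, and the projector onto $\ft$ kills $[F]$ and $g$. Therefore
\begin{equation}\label{low}
\CH^p(\fh(Z)\otimes\ft)=0\qquad\text{for }p\leq1.
\end{equation}
Extension of scalars is injective on rational Chow groups, so \eqref{low} also holds over $K$. For the same reason, identities between cycles defined over $K$ may be checked over $\C$.

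We consider moduli spaces of semistable objects in the Kuznetsov component of $Y_\C$, for the stability condition $\sigma$ of \cite{BLMS}. Let $v$ be the Mukai vector of square $2$ which is denoted by $\lambda_1+\lambda_2$ in \cite{LPZ1,LPZ2}.

\begin{thm}[\cite{LPZ1,LPZ2}]\label{LPZ}\leavevmode
\begin{enumerate}
\item The moduli space $M_\sigma(v)$ is $F$.
\item The singular locus of $M=M_\sigma(2v)$ is the complement $\Sym^2F$ of the stable locus. Its blow-up $\Mt\to M$ is a hyperk\"ahler variety of OG10-type. The local structure is the one described in \cite{LS}. In particular, the reduced exceptional locus is a bundle of smooth conics over $\Sym^2F\smallsetminus F$, and a bundle of smooth quadric threefolds over the diagonal $F$.
\item A general point of $M$ is the pushforward of an instanton bundle $\mathcal G$ on a smooth hyperplane section $Y'\subseteq Y$. Here $\mathcal G$ has rank $2$, $c_1(\mathcal G)=0$ and $\deg c_2(\mathcal G)=2$. The map $\mathcal G\mapsto(Y',c_2(\mathcal G))$ is birational onto the twisted intermediate Jacobian fibration, which parametrizes classes of one-cycles of degree $2$ on smooth hyperplane sections. This fibration is compactified by a Lagrangian fibration on a hyperk\"ahler variety birational to $\Mt$.
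\end{enumerate}
\end{thm}

The stability condition does not depend on the auxiliary line used to construct it \cite{LPZ1}, so semistability is invariant under $\mathrm{Aut}(\C/K)$. Hence the moduli stacks, the moduli spaces, the identifications in (1) and (2), and the blow-up $\Mt$ are defined over $K$; see \cite{BLMNPS} for the construction in families.

\subsection{Intermediate Jacobian fibrations and their twists.}\label{twists}
The lattice $H^2(X,\mathbb Z)$ of a variety of OG10-type is $U\oplus\Lambda_0$, where $\Lambda_0=U^2\oplus E_8(-1)^2\oplus A_2(-1)$. Its discriminant group has no non-zero isotropic element. So every primitive isotropic class $f$ lies in a summand $U$, and $f^\perp/f\cong\Lambda_0$. If $f$ is algebraic, then $f^\perp/f$ carries a Hodge structure. It defines a point in the $20$-dimensional arithmetic quotient of the period domain of $\Lambda_0$, which we call the \emph{reduced period} of $(X,f)$.

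\begin{thm}\label{LSV}
Let $J\to B=\PP^5$ be the compactified intermediate Jacobian fibration of a very general cubic fourfold. Let $f$ be the pullback of the hyperplane class and $\omega$ the class of the symplectic form.
\begin{enumerate}
\item (\cite{LSV,AF}, see also \cite{ACLS,MO}.) The variety $J$ is of OG10-type. The smooth locus $P\to B$ of the fibration is a commutative group scheme with connected fibers, and it acts on $J$. The map sending the cubic to the reduced period of $(J,f)$ is dominant.
\item (\cite{AR}, see also \cite{DMS}.) For every $c\in\C$ there is a hyperk\"ahler manifold $J_c$ of OG10-type with period $\omega+cf$ which is the twist of $J$ by an analytic $P$-torsor on $B$. If $J_c$ is projective, then this torsor has finite order.
\end{enumerate}
\end{thm}

\begin{thm}\label{Torelli}
Let $X$ and $X'$ be varieties of OG10-type such that $H^2(X,\mathbb Z)$ and $H^2(X',\mathbb Z)$ are Hodge isometric. Then there is an isomorphism of algebras $\fh(X)\cong\fh(X')$ which respects the Chern classes.
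\end{thm}

Indeed, $X$ and $X'$ are birational by the global Torelli theorem and Onorati's computation of the monodromy group \cite{On}. The isomorphism is then the correspondence of Rie\ss{} \cite{R14}, which is a specialization of the graph of an isomorphism.

\section{Proofs of the main results}

Up to the end of Subsection~\ref{powers} we use the notation of Subsection~\ref{cubic}. Motives and cycles are over $K$ unless stated otherwise.

\subsection{The two moduli spaces.}
In this subsection $X$ is either $F$ or $\Mt$, and $2n$ is its dimension, so that $n=2$ or $n=5$. The first lemma follows the method of B\"ulles \cite{Bu} and Floccari--Fu--Zhang \cite{FFZ}. We give the proof because we need to count the factors $\ft$.

\begin{lem}\label{diag}
There is a morphism $z\colon\ft\to\fh(X)$ such that the identity of $\fh(X)$ is a sum of
\begin{enumerate}
\item a morphism which factors through the $n$-fold product $z^n\colon\Sym^n\ft\to\fh(X)$,
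\item morphisms which factor through motives $\ft^{\otimes a}\otimes\LL^i$ with $a<n$, and,
\item if $X=\Mt$, morphisms which factor through motives $\fh(F\times F)\otimes\LL^i$.
\end{enumerate}
The value of the correspondence $z\in\CH^3(X\times Y)$ at a stable object $E$ is the primitive part of $\ch_3(E)$.
\end{lem}

\begin{proof}
Let $X^s\subseteq X$ be the stable locus. A universal object $\mathcal U$ exists after passing to a gerbe over $X^s$ banded by a finite cyclic group, and this does not change rational Chow groups. Let $p$ denote the projection along $Y$, and consider $\mathcal W=Rp_\ast R\mathcal Hom(\mathcal U_1,\mathcal U_2)[1]$ on $X^s\times X^s$. Markman's formula \cite{Mar} says that $c_{2n}(\mathcal W)$ is the class of the diagonal. It holds in the Chow ring and in the present setting by \cite{MZ,FFZ}.

Extend $\ch_a(\mathcal U)$ to a class on $X\times Y$, and let $\xi_a$ be the primitive part of this extension with respect to $Y$. Then $\xi_a\in\CH^{a-1}(\fh(X)\otimes\ft)$, so $\xi_a=0$ for $a\leq2$ by \eqref{low}. The pushforward of $\xi_a$ to $X\times\PP^5$ vanishes, and hence $\eta\cdot\xi_a=0$. The Todd class of $Y$ is a polynomial in $\eta$. By Grothendieck--Riemann--Roch, $\ch_i(\mathcal W)$ is therefore the restriction of a linear combination of exterior products of cycles on $X$ and of the classes
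\[
w_{ab}=p_\ast\big((\xi_a)_1\cdot(\xi_b)_2\big)\in\CH^{a+b-4}(X\times X),\qquad a,b\geq3,\quad a+b=i+4.
\]
View $\xi_a$ as a morphism $\ft\otimes\LL^{a-3}\to\fh(X)$, and put $z=\xi_3$. Then $w_{ab}=(\xi_a\otimes\xi_b)\circ q^\vee$. So the intersection product of $k$ such classes with an exterior product is a correspondence which factors through a Tate twist of $\ft^{\otimes k}$. Each $w_{ab}$ has codimension at least $2$, with equality only for $w_{33}$. Thus every monomial in $c_{2n}(\mathcal W)$ has $k<n$, except for a multiple of $w_{33}^n$. These monomials give the terms (2) and (1), and the case $X=F$ is proved.

If $X=\Mt$, there remains a cycle supported on $(D\times X)\cup(X\times D)$, where $D$ is the exceptional locus. By symmetry it suffices to treat $D\times X$. Write $D=D^\circ\sqcup D'$, where $D^\circ$ is the conic bundle and $D'$ the quadric bundle of Theorem~\ref{LPZ}. Let $\theta$ be an ample class on $X$. The rational Chow ring of a smooth conic or quadric threefold over any field is generated by an ample class. Hence the Chow groups of $D^\circ\times X$ and $D'\times X$ are spanned by powers of $\theta$ times pullbacks from $(\Sym^2F\smallsetminus F)\times X$ and $F\times X$, respectively.

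Let $\Gamma\subseteq F\times F\times D$ be the closure of the pullback of $D^\circ$ to $(F\times F)\smallsetminus\Delta_F$. By localization, $\CH_\ast(D\times X)$ is spanned by the pushforwards of the classes $\theta^j\beta\cap[\Gamma\times X]$ with $\beta\in\CH^\ast(F\times F\times X)$ and $\theta^j\beta'\cap[D'\times X]$ with $\beta'\in\CH^\ast(F\times X)$. As correspondences they factor through Tate twists of $\fh(F\times F)$ and of its summand $\fh(F)$.
\end{proof}

One component of the product will lie outside the range in which Lemma~\ref{crit} can be applied. It is handled by the next lemma.

\begin{lem}\label{scale}
Let $u=z_F$ if $X=F$, and $u=z$ if $X=\Mt$. Then the morphism $\int_Xu^{2n+1}\colon\ft^{\otimes(2n+1)}\to\LL^{2n}$ vanishes.
\end{lem}

\begin{proof}
We may work over $\C$. We claim that there is a rational self-map $\psi$ of $X$ of degree $2^{2n}$ such that $u(\psi(x))=-2u(x)$ in $\CH_1(Y)$ for general $x$.

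For $X=F$ this is Voisin's map \cite{V04}, which has degree $16$ and satisfies $2[\ell]+[\psi(\ell)]=\eta^3$. For $X=\Mt$ we use Theorem~\ref{LPZ}(3) to view a general point as a pair $(Y',\gamma)$, where $\gamma$ is an integral class of one-cycles of degree $2$ on $Y'$. By Lemma~\ref{diag} and Grothendieck--Riemann--Roch, $u(Y',\gamma)$ is the primitive part of the image of $-\gamma$ in $\CH_1(Y)$. Put $\psi(Y',\gamma)=(Y',2\eta^2-2\gamma)$. This map has degree $2^{10}$ because the intermediate Jacobian of $Y'$ has dimension $5$. The claim follows.

Resolve $\psi$ by a birational morphism $\alpha\colon X'\to X$ and a morphism $\beta\colon X'\to X$, with $X'$ smooth and projective. The class $\beta^\ast u+2\alpha^\ast u$ lies in the summand $\CH^2(\fh(X')\otimes\ft)$ of $\CH^2(X'\times F)$, and it vanishes over a general point of $X'$. By the Bloch--Srinivas argument it is a sum of pushforwards of classes in $\CH^1(Z\times F)$, where the $Z$ are resolutions of divisors in $X'$. Applying the projector onto $\ft$ and using \eqref{low}, we get $\beta^\ast u=-2\alpha^\ast u$. Hence
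\[
2^{2n}\int_Xu^{2n+1}=\int_{X'}(\beta^\ast u)^{2n+1}=(-2)^{2n+1}\int_Xu^{2n+1}.\qedhere
\]
\end{proof}

\begin{prop}\label{algebra}
Assume that $\CH^\ast(\ft_\lambda)=0$ for all partitions with $0<|\lambda|\leq2n$ other than $(1^9)$ and $(1^{10})$. Then $X$ has a tautological motive over $K$, with respect to $\ft$ and a representation $A$ of length $n$. The constituents $T_\lambda$ of $A$ satisfy $\lambda\subseteq(n)$ or, if $X=\Mt$, $\lambda\subseteq(2,2)$.
\end{prop}

\begin{proof}
The assumption for $\Mt$ contains the one for $F$, so in the case of $\Mt$ we may use the result for $F$.

\emph{Step 1: the motive.} By Lemma~\ref{diag}, $\fh(X)$ is a direct summand of $\Phi(R)$, where $R=\Sym^nT\oplus R'$ and $R'$ has length less than $n$. For $X=\Mt$ we use here that $\fh(F\times F)$ comes from a representation of length $4$. A constituent of $R\otimes R$ of length $9$ or $10$ has a row of length at least $5$. By Lemma~\ref{crit}, the idempotent of $\Phi(R)$ defining $\fh(X)$ is therefore tautological. So $\fh(X)\cong\Phi(A)$ for a subrepresentation $A\subseteq R$.

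The realization of $\Phi(R')$ has Hodge level less than $2n$, while $H^{2n,0}(X)\neq0$. Hence the term (1) of Lemma~\ref{diag} is non-zero in cohomology, and so is $z$. As $b_2(X)\leq24$, it follows that $A^2$ is the sum of $T$ and a trivial representation. By Lemma~\ref{crit}, the morphism $u$ of Lemma~\ref{scale} is a non-zero multiple of the inclusion $\ft=\Phi(T)\to\Phi(A)$. For the same reason the Chern classes and the Poincar\'e pairing are tautological.

\emph{Step 2: the representation $A$.} The action of $\mathrm{SO}(T)$ on $A=H^\ast(X)$ is the action of the special Mumford--Tate group. So it respects the cup product, and by Lemma~\ref{Weyl} the same is true for $\mathrm O(T)$. By Subsection~\ref{LLV}, its Lie algebra acts through the inclusion $\so(T)\subseteq\fg(X)$. Theorem~\ref{GKLR} and the branching rule for orthogonal groups now give the assertion on the constituents of $A$. They also show that
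\[
A=S\oplus A',
\]
where $A'$ has length less than $n$, and $S\cong T_{(n)}$ is the image of the traceless part of $\Sym^nT$ under the cup product. For $X=\Mt$, the space $N$ of \eqref{gen} is a subrepresentation of length $2$. All constituents of $A$ have at most two rows. Consequently $(1^9)$ and $(1^{10})$ do not occur in any of the tensor products below.

\emph{Step 3: multiplication by $V$.} Call a subrepresentation $W\subseteq A$ \emph{good} if the restriction of $\mu$ to $\Phi(W)\otimes\fh(X)$ is tautological. Sums of good subrepresentations are good. If $W$ and $W'$ are good, then $\mu$ restricts to a tautological morphism $\Phi(W)\otimes\Phi(W')\to\Phi(W\cdot W')$ with a tautological section. By associativity, $W\cdot W'$ is good. Trivial subrepresentations are good by Lemma~\ref{crit}.

We claim that $T\subseteq A^2$ is good. As the Poincar\'e pairing is tautological, it suffices to show that the trilinear form
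\[
\ft\otimes\Phi(A)\otimes\Phi(A)\longrightarrow\LL^{2n}
\]
given by the product and $\int_X$ is tautological. If one of the two copies of $A$ is replaced by $A'$, the lengths add up to at most $2n$, and Lemma~\ref{crit} applies. It remains to consider $\ft\otimes\Phi(S)\otimes\Phi(S)$. The morphism $u^n\colon\Sym^n\ft\to\fh(X)$ is tautological by Lemma~\ref{crit}, so it maps $\ft_{(n)}$ isomorphically onto $\Phi(S)$. Under this identification the remaining component is a multiple of a restriction of $\int_Xu^{2n+1}$, which vanishes by Lemma~\ref{scale}. This proves the claim. It follows that $V$ is good, which settles the case $X=F$.

\emph{Step 4: the remaining products.} Let $X=\Mt$. The restriction of $\mu$ to $\Phi(N)\otimes\Phi(N)$ is tautological by Lemma~\ref{crit}, since $2+2+5\leq10$. By Step~3, the product $\Phi(V)\otimes\Phi(N)\to\Phi(V\cdot N)$ is tautological and has a tautological section. Using this section twice, we compute $\mu$ on $\Phi(V\cdot N)\otimes\Phi(V\cdot N)$ by first multiplying the two factors $\Phi(N)$, and then multiplying the result by the two factors $\Phi(V)$. Each of these operations is tautological. By \eqref{gen}, so is $\mu$.
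\end{proof}

Combining this with Theorem~\ref{FLV}, we recover the results of \cite{SV,FLV1,FLV2} on $F$ in the form needed below.

\begin{cor}\label{Fano}
The variety $F$ has a tautological motive over $K$. The morphism $z_F$ and all classes in $\CH^\ast(F\times F)$ are tautological.
\end{cor}

\subsection{Powers of the generic cubic fourfold.}\label{powers}

\begin{prop}\label{Franchetta}
Let $\lambda$ be a partition of $m$, where $0<m\leq10$, and assume $\lambda\neq(1^9),(1^{10})$. Then $\CH^\ast(\ft_\lambda)=0$ over $K$.
\end{prop}

A finite set $\Sigma\subseteq\PP^5$ is a \emph{Cayley--Bacharach set} if every cubic through all but one of its points contains $\Sigma$. We use the following case of a theorem of Levinson and Ullery \cite{LU}: a Cayley--Bacharach set with at most $10$ points lies in a plane or on a union of two lines.

If such a set is not contained in a plane, then the two lines are skew and each of them contains at least four of the points. Indeed, suppose that one of them contains at most three. Then a hyperplane through the other line and two further hyperplanes separate any one of these points from the rest of $\Sigma$. So in the non-planar case both lines lie on every cubic containing $\Sigma$.

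\begin{proof}[Proof of Proposition~\ref{Franchetta}]
Let $\pi$ be the projector of $\fh(Y^m)$ onto the traceless $\lambda$-isotypic part of $(\ft\otimes\LL)^{\otimes m}$. Call a cycle on $Y^m$ \emph{negligible} if it is killed by $\pi$. We have to show that all cycles are negligible.

\emph{Step 1: four kinds of negligible cycles.}

(a) Cycles supported on a diagonal $\{y_i=y_j\}$ are negligible. Indeed, consider the composition of $\Delta_\ast\colon\fh(Y)\otimes\LL^4\to\fh(Y\times Y)$ with the projection onto $(\ft\otimes\LL)^{\otimes2}$. It is tautological by Theorem~\ref{FLV} and Lemma~\ref{crit}, so it factors through $q^\vee$. The traceless projector kills the image of $q^\vee$.

(b) For any choice of the last factor, restrictions of cycles on $Y^{m-1}\times\PP^5$ are negligible, since the primitive projector kills the powers of $\eta$. This includes all multiples of the classes $\eta_i$, by the self-intersection formula for $Y\subseteq\PP^5$.

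(c) Let $C\subseteq Y^m$ be the closed set of tuples lying on a union of two lines contained in $Y$. Cycles supported on $C$ are negligible. To see this, fix a map $\epsilon\colon\{1,\dots,m\}\to\{1,2\}$ and consider the variety of all $(\ell_1,\ell_2,y_1,\dots,y_m)$ with $y_i\in\ell_{\epsilon(i)}$. It is a fiber product of projective line bundles over $F\times F$, and $C$ is the union of the images of these varieties. By the projective bundle formula and (b), we only need to consider the pullback of a class $\alpha\in\CH^\ast(F\times F)$. The primitive part of its image in $Y^m$ is dual to the form
\[
\ft^{\otimes m}\longrightarrow\LL^p,\qquad \int_{F\times F}\alpha\cdot\prod_{i=1}^m(z_F)_{\epsilon(i)},
\]
for the appropriate $p$. This form is tautological by Corollary~\ref{Fano}. Since $T_\lambda$ has no invariants, the cycle is killed by $\pi$.

(d) If $m\geq9$, then cycles which are alternating under the symmetric group are negligible, because $\lambda\neq(1^m)$.

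\emph{Step 2: reduction to plane sections.} We use a variant of the stratification argument of \cite{FLV1}. Let $\mathbb A$ be the affine space of cubic forms over $\overline\Q$, and let $\mathcal Y^m\subseteq\mathbb A\times(\PP^5)^m$ be the $m$-th fiber power of the universal cubic. Its generic fiber over $\mathbb A$ is $Y^m$. For an irreducible closed subset $Z\subseteq(\PP^5)^m$, let $\mathcal Y_Z\subseteq\mathcal Y^m$ be the closure of the fiber over the generic point of $Z$. The fibers of $\mathcal Y^m\to(\PP^5)^m$ are vector spaces. Hence the Chow group of the preimage of any closed set $Z'$ is spanned by the classes $[\mathcal Y_Z]$ with $Z\subseteq Z'$. We show by induction on $\dim Z$ that their restrictions to $Y^m$ are negligible.

Let $(y_1,\dots,y_m)$ be the geometric generic point of $Z$. By (a), we may assume that the $y_i$ are distinct. Suppose that some $y_i$ is not a base point of the cubics through the other points. Let $\mathcal Y_Z'\subseteq\mathcal Y^{m-1}\times\PP^5$ be defined like $\mathcal Y_Z$, but without the condition that the cubic contains $y_i$. Intersecting $\mathcal Y'_Z$ with the Cartier divisor given by this condition yields $[\mathcal Y_Z]$ plus a cycle supported over a proper closed subset of $Z$. We conclude by (b) and induction.

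Otherwise the $y_i$ form a Cayley--Bacharach set. If they do not lie in a plane, we conclude by (c). It remains to treat coplanar points. Let $G$ be the Grassmannian of planes in $\PP^5_K$ and $\mathcal E\to G$ the family of plane sections of $Y$. It is flat because $Y_\C$ contains no plane. Put $G'=G$ if $m\geq9$. If $m\leq8$, let $G'\subseteq G$ be the closed set of singular plane sections. At most eight distinct points on a smooth plane cubic impose independent conditions on cubics. So in both cases the restriction of $\mathcal Y_Z$ to $Y^m$ lies in the image of the fiber power $\mathcal E^m|_{G'}$. It suffices to show that all cycles on $\mathcal E^m|_{G'}$ have negligible image in $Y^m$.

\emph{Step 3: plane sections.} Let $s$ be a point of the scheme $G'$, and let $E$ be the corresponding plane cubic over the residue field of $s$. Consider the following cycles on $E^m$:
\begin{enumerate}[label=(\roman*)]
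\item cycles supported on a diagonal;
\item multiples of some $\eta_i$, and flat pullbacks along a projection $E^m\to E^{m-1}$;
\item cycles supported on tuples which lie on a union of two lines contained in $E$;
\item alternating cycles, if $m\geq9$.
\end{enumerate}
Each of them extends to a cycle of the same kind over the closure of $s$, and by Step~1 this extension has negligible image in $Y^m$. For the flat pullbacks this uses (b): replacing the forgotten factor by the plane itself gives a cycle on $Y^{m-1}\times\PP^5$ with the required restriction. By localization and induction on the dimension of the closure of $s$, it is enough to show that the cycles (i)--(iv) span $\CH_\ast(E^m)$.

Suppose that $E$ is smooth, so that $m\geq9$. The zero-cycle $\eta/3$ gives a decomposition $\fh(E)=\mathbf 1\oplus\fh^1(E)\oplus\LL$. Modulo (ii), every class $\gamma$ lies in the summand $\fh^1(E)^{\otimes m}$. As $E$ has genus one, the part of $\fh^1(E)\otimes\fh^1(E)$ which is invariant under the exchange of factors is isomorphic to $\LL$, and it is generated by $\Delta_E-\frac13(\eta_1+\eta_2)$. So for every transposition $\tau$, the class $\gamma+\tau_\ast\gamma$ is a combination of cycles (i) and (ii). Modulo these cycles, $\gamma$ equals its antisymmetrization, which is of type (iv).

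Suppose that $E$ is singular. We may pass to a finite extension of the residue field, since pushforward is surjective and preserves the cycles (i)--(iv). We can then assume that the normalization of $E_{\mathrm{red}}$ is a disjoint union of projective lines. Modulo multiples of the $\eta_i$, the group $\CH_\ast(E^m)$ is now spanned by products of irreducible components of $E$. Choose a component $E_0$ such that all other components are lines; there are at most two of these. In every factor we express $[E_0]$ in terms of $[E]$ and these lines. A product with a factor $[E]$ is of type (ii), and all other products are of type (iii).
\end{proof}

Propositions~\ref{algebra} and~\ref{Franchetta} together give the first case of Theorem~\ref{motive}.

\begin{cor}\label{generic}
The tenfold $\Mt$ has a tautological motive over $K$, and hence over $\C$.
\end{cor}

\subsection{Arbitrary tenfolds with an isotropic class.}
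From now on we work over $\C$.

\begin{proof}[Proof of Theorem~\ref{motive}]
We show that $X$ has a tautological motive. Let $f$ be a primitive isotropic divisor class and $a$ an ample class. Put $X$ into a smooth projective family over an irreducible base which is complete among the deformations keeping $f$ and $a$ algebraic.

The data in Definition~\ref{deftaut} consist of finitely many cycles on powers of the variety, subject to finitely many identities; note that $\ft$ is a summand of its motive. If such cycles exist on a very general fiber, they exist on the geometric generic fiber. They then specialize to every fiber, since specialization is compatible with intersection products, pullbacks, proper pushforwards and cycle classes. So we may assume that $X$ is a very general member of the family. As $\langle f,a\rangle^\perp$ has finite index in $f^\perp/f$, the reduced period of $(X,f)$ is then very general.

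By Theorem~\ref{LSV}(1), this reduced period is also that of $(J,f)$ for some very general cubic. The variety $\Mt_\C$ has a primitive isotropic divisor class by Theorem~\ref{LPZ}(3), and the rational Hodge structure underlying its reduced period is $T$. Hence the reduced period of $\Mt_\C$ is also a dominant function of the cubic. We can therefore choose $Y$, with algebraically independent coefficients, such that $X$, $J$ and $\Mt_\C$ have the same reduced period.

Let $X'$ be $X$ or $\Mt_\C$. The Hodge isometry between the lattices $f^\perp/f$ of $X'$ and $J$ extends to an isometry $H^2(X',\mathbb Z)\cong H^2(J,\mathbb Z)$ matching the isotropic classes. It takes the period of $X'$ to a multiple of $\omega+cf$ for some $c\in\C$. Thus $X'$ and $J_c$ have Hodge isometric lattices. In particular $J_c$ is projective, by Huybrechts' projectivity criterion.

By Theorem~\ref{LSV}(2), $J_c$ is the twist of $J$ by an analytic $P$-torsor of some finite order $d$. Multiplication by $d$ on $P$ is \'etale and surjective, so this torsor is induced from a torsor under $P[d]$. The latter is algebraic, by the comparison theorem for the constructible sheaf $P[d]$. So $J_c$ is the analytification of the proper algebraic space $Q\times^PJ$, for an \'etale $P$-torsor $Q$ of finite order. By GAGA this space is a projective variety, and $Q$ is an open subvariety of it.

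Theorem~\ref{Torelli} and Lemma~\ref{torsor} now give isomorphisms of algebras $\fh(X')\cong\fh(J_c)\cong\fh(J)$ which respect Chern classes. Applying this to both choices of $X'$, we obtain such an isomorphism $\fh(X)\cong\fh(\Mt_\C)$. By Corollary~\ref{generic}, $X$ has a tautological motive. None of these steps changes the representation $A$ or its product, so the constituents of $A$ are as in Proposition~\ref{algebra}.
\end{proof}

\subsection{Consequences for the Chow ring.}
Let $X$ satisfy \eqref{I}, and fix an isomorphism $\fh(X)\cong\Phi(A)$ as just constructed. The group $\mathrm O(T)$ acts on $A=H^\ast(X)$ by automorphisms of graded algebras preserving $\int_X$. By the Fujiki relation it preserves the Beauville--Bogomolov form. So this form restricts to a non-zero multiple of $q$ on $T$, and the trivial summand of $A^2$ is $T^\perp$. The class $\mathfrak B$ is invariant, and we define $L$ to be its tautological lift.

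The group $\CH^1(X)$ injects into cohomology, so every divisor class lies in the summand $\Phi(A^2)$. We have $\NS(X)=T^\perp\oplus T_0$ with $T_0=\NS(X)\cap T$, and $q$ is non-degenerate on $T_0$. Hence the divisors in $T_0$ split off, and we get an orthogonal decomposition
\begin{equation}\label{tprime}
\ft=(T_0\otimes\LL)\oplus\ft',
\end{equation}
where $\ft'$ is a quadratic motive of rank $24-\rho(X)\geq2$.

\begin{proof}[Proof of Theorem~\ref{split}]
Let $\pi_{2k}$ be the projector onto $\Phi(A^{2k})$. These projectors form a Chow--K\"unneth decomposition. Tautological morphisms preserve degrees, which proves (2). It also shows that the Chern classes, like the divisors, lie in $\CH^\ast(X)_0$.

The group $\mathrm O(T)$ permutes the Lefschetz triples, so it normalizes $\fg(X)\cong\bigwedge^2\widetilde H$ and acts on it through $\widetilde H$. Thus $\fg(X)$ is a representation of length $2$, and both the bracket and the action $\fg(X)\otimes A\to A$ are equivariant. Applying $\Phi$, we obtain a Lie algebra object $\bigwedge^2\Phi(\widetilde H)$ which acts on $\fh(X)$.

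By \eqref{tprime}, $\Phi(\widetilde H)$ is the orthogonal sum of $\ft'\otimes\LL^{-1}$ and a sum $\mathfrak n$ of Tate motives. The realization of $\mathfrak n$ is the sum of $\NS(X)$ and the hyperbolic plane. The bracket is given by contraction, so $\bigwedge^2\mathfrak n$ is a Lie subalgebra. It is a sum of Tate motives with realization $\fg_{\NS}(X)$. An element of $\fg_{\NS}(X)$ of degree $2d$ therefore acts by a morphism $\LL^d\otimes\fh(X)\to\fh(X)$, that is, by a class in $\CH^{10+d}(X\times X)$. This defines the Lie algebra homomorphism $\varphi$.

The part of $\fg(X)$ of degree $2$ acts by the cup product, whose tautological lift is $\mu$. Hence $\varphi(e_a)=\Delta_\ast(a)$. The operator $h$ is multiplication by $2k-10$ on $A^{2k}$, which gives (1). Finally, the statements that $\so(H^2(X))$ acts by derivations and kills the Chern classes are identities between equivariant maps of representations of length at most $12$. They are preserved by $\Phi$, which completes the proof of (3).
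\end{proof}

\begin{proof}[Proof of Theorem~\ref{BV}]
By \eqref{tprime}, a morphism which is tautological for $\ft$ is a matrix of morphisms which are tautological for $\ft'$. The divisor classes are tautological for $\ft'$ as well. So $\fh(X^k)$ is a direct summand of a sum of motives $\ft'^{\otimes a}\otimes\LL^i$ with $a\leq5k$, and the components
\[
\LL^p\longrightarrow\ft'^{\otimes a}\otimes\LL^i
\]
of any class in $R^p(X^k)$ are tautological for $\ft'$. Such a component is zero if $a$ is odd. If $a$ is even, then $a\leq2\lfloor5k/2\rfloor\leq2(24-\rho(X))$. By Lemma~\ref{Weyl}, the component vanishes as soon as its realization does.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{zero}]
The class $o$ is tautological, so $\pi_0=o\times X$. Viewed as a form on $\fh(X)^{\otimes11}$, the modified diagonal is obtained by applying $1-\pi_0$ to each factor, multiplying, and applying $\int_X$. By multiplicativity, the product of $11$ factors of degree at least $2$ lies in degree at least $22$, and so it vanishes. This proves (1).

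The class of a point $x$ is the same datum as the homomorphism of algebras $x^\ast\colon\fh(X)\to\mathbf 1$. The class $L$ is the inverse of a perfect pairing on $\Phi(A^2)$, so $L_\ast(x)$ determines the restriction of $x^\ast$ to $\Phi(A^2)$. By \eqref{gen}, the algebra $\fh(X)$ is generated by $\Phi(A^2)$ and $\Phi(N)$. As $N$ has length $2$ and degree $6$, the motive $\Phi(N)$ is the tensor product of $\LL$ with an effective motive. Hence $\Hom(\Phi(N),\mathbf 1)=0$, and $x^\ast$ is determined by $L_\ast(x)$. This proves (2).
\end{proof}

\appendix
\section{An auxiliary lemma on torsors}

\begin{lem}\label{torsor}
Let $X\to B$ be a morphism of smooth projective complex varieties. Let $P\to B$ be a smooth commutative group scheme of finite type with connected fibers which acts on $X$. Let $Q$ be an \'etale $P$-torsor of finite order. Assume that $Q$ is a variety and that $X'=Q\times^PX$ is a projective variety. Then there is an isomorphism of algebras $\fh(X')\cong\fh(X)$ which respects the Chern classes.
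\end{lem}

\begin{proof}
Let $\mathrm M(Z)$ be the Voevodsky motive, with rational coefficients, of a smooth complex variety $Z$. The diagonal makes it a coalgebra, and it represents the Chow groups of $Z$. Chow motives embed fully faithfully and contravariantly into Voevodsky motives. So we have to construct an isomorphism of coalgebras $\mathrm M(X)\to\mathrm M(X')$ which respects Chern classes. We use the same symbol for a morphism of varieties and the induced morphism of motives.

Let $d$ be the order of $Q$. There is a $B$-morphism $\nu\colon Q\to P$ with $\nu(p+w)=dp+\nu(w)$ for $p\in P$ and $w\in Q$. \'Etale locally on $B$, it is multiplication by $d$ followed by a translation. By \cite{AHP}, the relative motive of $P$ over $B$ is a finite direct sum of symmetric powers of its first piece, and multiplication by $d$ acts on the $k$-th symmetric power as $d^k$. So $\nu$ induces an isomorphism of relative motives over $B$. By base change, $\nu\colon\mathrm M(Q\times_BZ)\to\mathrm M(P\times_BZ)$ is an isomorphism for every smooth variety $Z$ with a morphism to $B$. Using the zero section $0$ of $P$, put
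\[
s_Z=\nu^{-1}\circ0\colon\mathrm M(Z)\longrightarrow\mathrm M(Q\times_BZ).
\]
This is a morphism of coalgebras. It is natural in $Z$, and it is a section of the projection.

Let $\alpha\colon Q\times_BX\to X'$ be the quotient map, and define $\alpha'\colon Q\times_BX'\to X$ by $\alpha'(w,\alpha(w,x))=x$. Put $\phi=\alpha\circ s_X$ and $\phi'=\alpha'\circ s_{X'}$. We have $\alpha'(w',\alpha(w,x))=(w-w')\cdot x$. By naturality, $\phi'\circ\phi$ is the composition
\[
\mathrm M(X)\xrightarrow{\ s\ }\mathrm M(Q\times_BQ\times_BX)\xrightarrow{\ \delta\ }\mathrm M(P\times_BX)\longrightarrow\mathrm M(X),
\]
where $s=s_{Q\times_BX}\circ s_X$, $\delta(w',w,x)=(w-w',x)$, and the last arrow is the action. Now $d(w-w')=\nu(w)-\nu(w')$ and $(\nu\times\nu)\circ s=(0,0)$. Hence $\delta\circ s$ and the zero section agree after composition with multiplication by $d$ on $P$. As the latter is invertible on $\mathrm M(P\times_BX)$, the morphism $\delta\circ s$ is the zero section. So $\phi'\circ\phi=\id$. The same argument, with the action of $P$ on $X'$, gives $\phi\circ\phi'=\id$.

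Finally, $\alpha$ and the projection $\mathrm{pr}\colon Q\times_BX\to X$ are both smooth, and both relative tangent bundles are the pullback of the Lie algebra of $P$. Hence $\alpha^\ast c_i(X')=\mathrm{pr}^\ast c_i(X)$. Pulling back along $s_X$ gives $\phi^\ast c_i(X')=c_i(X)$.
\end{proof}

\end{document}
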